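\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title[Asymptotic velocities in Yang-Mills-Higgs dynamics]{Asymptotic velocities of monopoles and vortices in Yang-Mills-Higgs dynamics at arbitrary energy}
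\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35B40, 70S15; Secondary 35Q51, 35L71}
\keywords{Yang-Mills-Higgs equations, monopoles, vortices, asymptotic velocity, Virial}

\begin{document}

\begin{abstract}
We consider Yang-Mills-Higgs equations with broken symmetry, among them the abelian Higgs model, the monopole model of 't Hooft and Polyakov, and the bosonic electroweak model. For every smooth solution of finite energy, we prove that the energy and momentum densities converge in the variable $x/t$ as $t\to+\infty$, and that the limit describes matter in free motion. For vortices and monopoles, the topological charge splits into finitely many integers, which travel with distinct asymptotic velocities smaller than the speed of light. No smallness, symmetry or spatial decay rate is assumed. The proof uses a Virial identity across a moving hyperplane, chosen by a maximum principle, and a gauge invariant lower bound on the stress, which controls the tension of the long range electromagnetic field.
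\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The model}
Let $d\in\{2,3\}$, and let $\R^{1+d}$ carry the Minkowski metric $m$ of signature $(-,+,\dots,+)$. Let $G$ be a compact Lie group, with an invariant inner product on its Lie algebra $\fg$, acting orthogonally on a Euclidean space $V$. The Yang-Mills-Higgs equations for a connection $D=\partial+A$ with curvature $F$, and a field $\phi$ with values in $V$, are
\begin{equation}\label{YMH}
D^\al F_{\al\bt}=J_\bt,\qquad D^\al D_\al\phi=\nabla U(\phi),
\end{equation}
where $\ip{J_\bt}{X}=\ip{X\phi}{D_\bt\phi}$ for $X\in\fg$. We assume:
\begin{enumerate}
\item[(H1)] $U$ is an invariant polynomial of degree at most four, it vanishes on an orbit $G\phi_0$, and $U\geq c\dist(\cdot,G\phi_0)^2$ for some $c>0$.
\item[(H2)] The stabilizer $H$ of $\phi_0$ is finite, or else $d=3$ and $H$ is abelian.
\end{enumerate}
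The main examples have $U=\frac\lambda8(1-|\phi|^2)^2$ with $\lambda>0$, see \cite{MS}. They are the \emph{vortex model} ($d=2$, $G=U(1)$, $V=\mathbb C$), the \emph{monopole model} ($d=3$, $G=SO(3)$, $V=\fg=(\R^3,\times)$), and the electroweak model ($d=3$, $G=SU(2)\times U(1)$, $V=\mathbb C^2$). In the last two $H$ is a circle, so that one component of $F$, the photon, has no mass.

The energy-momentum tensor
\[
T_{\al\bt}=\ip{F_{\al\gamma}}{F_\bt{}^\gamma}+\ip{D_\al\phi}{D_\bt\phi}-m_{\al\bt}\Big(\frac14\ip{F_{\gamma\delta}}{F^{\gamma\delta}}+\frac12\ip{D_\gamma\phi}{D^\gamma\phi}+U\Big)
\]
satisfies $\partial_\al T^{\al\bt}=0$. We write $e=T^{00}$ and $P^i=T^{0i}$. Then
\[
e\sim|F|^2+|D\phi|^2+U(\phi),\qquad |T|\lesssim e,\qquad |P|\leq e,
\]
where $|\cdot|$ always denotes a Euclidean norm. Thus energy travels with speed at most one, and $\cE=\int e\,dx$ is conserved.

Vortices and monopoles also carry a topological charge. In the vortex model put $b=iF_{12}$ and $j=\ip{i\phi}{D\phi}$. In the monopole model put $B=(F_{23},F_{31},F_{12})$. The respective charge densities are
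\begin{equation}\label{charge}
\begin{aligned}
\varrho&=\frac1{2\pi}(b+\curl j)=\frac1\pi\Big(\frac12(1-|\phi|^2)b+\ip{iD_1\phi}{D_2\phi}\Big),\\
\varrho&=\frac1{4\pi}\dv\ip{\phi}{B}=\frac1{4\pi}\sum_i\ip{D_i\phi}{B_i}.
\end{aligned}
\end{equation}
They obey the Bogomolny inequality $e\geq M_*|\varrho|$, with $M_*=\pi\min(1,\sqrt\lambda)$ and $M_*=4\pi$ respectively.

\medskip

Smooth solutions of \eqref{YMH} are global, by the works of Eardley and Moncrief \cite{EM}, Burzlaff and Moncrief \cite{BM}, and Burzlaff and O'Murchadha \cite{BO}. Much less is known about their behavior for large times. The large data decay results of Glassey and Strauss \cite{GS} rest on conformal multipliers, and concern models without solitons. When the symmetry is broken, the known results are perturbative. Tsutsumi \cite{Ts} studied the stability of the vacuum. Stuart \cite{St1,St2} justified Manton's geodesic approximation for solitons of speed $\ve$, on times of order $1/\ve$; see also \cite{Pal,GJ}. Gustafson and Sigal \cite{GuS} followed well separated vortices on long finite intervals. Recently, L\"uhrmann, Palacios, Pusateri, Schlag and Shahshahani \cite{LPPSS} proved asymptotic stability of the self-dual vortex of degree one in the equivariant class.

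The usual picture of a collision is that the solitons leave with definite velocities, so that one may speak of scattering angles and of radiated energy \cite{MS}. The existence of such velocities for general data is a basic part of the soliton resolution conjecture for \eqref{YMH}. To our knowledge it was open in all the models above.

\subsection{Main results}
We prove that these velocities always exist. Below, $\rightharpoonup$ denotes convergence of measures against bounded continuous functions.

\begin{thm}\label{TH1}
Assume \emph{(H1)--(H2)}, and let $(A,\phi)$ be a smooth solution of \eqref{YMH} with energy $\cE<\infty$. There is a measure $\mu\geq0$ of mass $\cE$ on the closed unit ball of $\R^d$ such that, as $t\to+\infty$,
\begin{equation}\label{AS}
t^de(t,tv)\,dv\rightharpoonup\mu,\qquad t^dP(t,tv)\,dv\rightharpoonup v\mu.
\end{equation}
Moreover, for all $f\in C_c((0,\infty)\times\R^d)$, with $v^0=1$,
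\begin{equation}\label{dust}
\lim_{L\to\infty}\iint f(t,x)L^dT^{\al\bt}(Lt,Lx)\,dxdt=\iint f(t,tv)\,v^\al v^\bt\,d\mu(v)dt.
\end{equation}
\end{thm}

\begin{thm}\label{TH2}
In the vortex and monopole models there are, in addition, distinct velocities $v_1,\dots,v_N$ with $|v_l|<1$ and nonzero integers $q_1,\dots,q_N$, where $N\geq0$, such that
\begin{equation}\label{AS2}
t^d\varrho(t,tv)\,dv\rightharpoonup\sum_{l=1}^Nq_l\,\delta_{v_l},\qquad\mu(\{v_l\})\geq\frac{M_*|q_l|}{\sqrt{1-|v_l|^2}}.
\end{equation}
The conclusions of both theorems also hold for monopoles in the Prasad-Sommerfield limit $\lambda=0$, under the boundary condition $|\phi(0,\cdot)|-1\in L^6(\R^3)$.
\end{thm}

The same statements hold as $t\to-\infty$. Hence every collision has well defined incoming and outgoing charges, velocities, energies and momenta. Each atom $v$ of $\mu$ behaves as a free relativistic particle with energy-momentum $\mu(\{v\})(1,v)$. If $v$ is not an atom, the energy in any region $|x-vt|\leq o(t)$ tends to zero. In particular, local energy decay holds along all rays but countably many. Finally, \eqref{dust} excludes any force that survives at scale $t$, such as a flux tube joining two receding clusters.

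\medskip

The proof exploits the local conservation of momentum. Virial identities of this kind were used for scalar fields by Kowalczyk, Martel and Mu\~noz \cite{KMM}, and with a weight whose scale grows in time by Alejo and Mu\~noz \cite{AM}. Here the stress across a hyperplane has no sign, for two reasons.

First, the stress may be very negative inside a cluster, and the motion of the clusters is unknown. In $N$-body scattering, Graf \cite{Graf} and Derezi\'nski \cite{Der} deal with this by means of convex weights that are flat along the clusters; the notion of asymptotic velocity comes from that theory. We select the hyperplane instead by touching a stress potential with a parabola, as in the Alexandrov-Bakelman-Pucci method \cite{CC}. Very little energy can lie near a contact point.

Second, even a weak gauge field is under tension along its field lines. We show that this tension averages out, up to integrable errors, using a different argument in each of three ranges of wavelength. Short waves are treated in Uhlenbeck's local gauges \cite{Uh}, intermediate ones through 't Hooft's electromagnetic tensor \cite{tH}, and the longest ones by Huygens' principle.

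\subsection{Organization of this paper}
Section \ref{2} contains the Virial identity and the lower bounds on the stress (Proposition \ref{stress} and Lemma \ref{long}). Theorem \ref{TH1} is proved in Section \ref{3}. Section \ref{4} deals with topological charges and with the case $\lambda=0$. Constants may depend on the model and on $\cE$.

\section{Virial estimates}\label{2}

\subsection{Virial identity}
For a real covector $\nu$ we write $T_\nu=T^{\al\bt}\nu_\al\nu_\bt$. We always assume $|\nu|\leq4$.

\begin{lem}[Virial identity]\label{virial}
For each unit vector $\theta\in\R^d$ there is a Lipschitz function $\Psi(t,y)$ on $\R^2$, convex in $y$, with $\Psi(0,0)=0$ and
\[
\partial_y\Psi=\int_{x\cdot\theta<y}e,\qquad\partial_t\Psi=-\int_{x\cdot\theta<y}P\cdot\theta.
\]
For $|\xi|\leq3$ and $\nu=(-\xi,\theta)$, one has in the sense of distributions
\begin{equation}\label{dI}
(\partial_t+\xi\partial_y)^2\Psi=\int_{x\cdot\theta=y}T_\nu.
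\end{equation}
\end{lem}

\begin{proof}
Since $T\in L^\infty_tL^1_x$, the equations $\partial_\al T^{\al\bt}=0$ may be integrated over half-spaces. The equation with $\bt=0$ is the compatibility condition for $\Psi$. The others give $\partial_t^2\Psi=\int_{x\cdot\theta=y}T^{ij}\theta_i\theta_j$. Expanding the square yields \eqref{dI}.
\end{proof}

The function $\Psi$ is the Airy potential of the projected tensor; see \cite{Serre} for the role of such potentials in the theory of positive divergence-free tensors. The rest of this section bounds averages of $T_\nu$ from below.

\subsection{The Maxwell stress}
For a complex two-form $f$ on a Minkowski space $\R^{1+n}$, $n\geq2$, let
\[
S_\nu[f]:=\iota_\nu f\cdot\overline{\iota_\nu f}-\frac14(\nu\cdot\nu)f_{\al\bt}\overline{f^{\al\bt}}.
\]
Contractions and products of covectors are taken with the Minkowski metric. For vector valued forms we sum over components. If $k\neq0$ is real and null and $k\cdot a=0$, then
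\begin{equation}\label{null}
S_\nu[k\wedge a]=(k\cdot\nu)^2\,a\cdot\bar a\geq0,
\end{equation}
because the metric is nonnegative on $k^\perp$.

\begin{lem}\label{alg}
For every real covector $k\neq0$ and every complex two-form $f$,
\[
S_\nu[f]\geq-C|k|^{-1}|f|\big(|k\wedge f|+|\iota_kf|\big).
\]
\end{lem}

\begin{proof}
Assume $|k|=1$ and put $\sigma=|k\wedge f|+|\iota_kf|$. The identity $(k\cdot k)f=\iota_k(k\wedge f)+k\wedge\iota_kf$ gives $|k\cdot k||f|\lesssim\sigma$. There is a unit null covector within $C|k\cdot k|$ of $k$, and replacing $k$ by it multiplies $\sigma$ by at most a constant. So we may suppose that $k$ is null.

Let $X$ be the vector of Euclidean length one with $k(X)=1$, and let $a=\iota_Xf$. Then $f=k\wedge a+\iota_X(k\wedge f)$ and $|k\cdot a|\lesssim|\iota_kf|$. After changing $a$ by $O(\sigma)$, we have $f=k\wedge a+O(\sigma)$ with $k\cdot a=0$. Since $\sigma\lesssim|f|$, the result follows from \eqref{null}.
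\end{proof}

Fix an even mollifier $\eta\geq0$ on $\R^{1+d}$, of integral one and supported in the unit ball, and let $\eta_r$ be its rescaling to radius $r\geq1$. Write $\cD f=(df,\partial^\al f_{\al\,\cdot})$. We have $0\leq1-\hat\eta(rk)^2\lesssim\min(1,r|k|)$. Therefore Plancherel's theorem in space-time and Lemma \ref{alg} give, for two-forms $f\in L^2(\R^{1+d})$,
\begin{equation}\label{Pl}
\int S_\nu[f]\geq\int S_\nu[\eta_r*f]-C\|f\|_{L^2}\big\|\min(r,|k|^{-1})\widehat{\cD f}\big\|_{L^2}.
\end{equation}

Next we define the electromagnetic field, following 't Hooft \cite{tH}. Let $\fh$ be the Lie algebra of $H$, and $\pi_\fh$ the orthogonal projection onto it. A point near $G\phi_0$ has the form $\phi=g(\phi_0+z)$, with $z\perp\fg\phi_0$ and $|z|=\dist(\phi,G\phi_0)$. The pair $(g,z)$ is unique up to $(gh^{-1},hz)$, $h\in H$. Let $\chi_0$ be a cutoff with small support, equal to one near zero, and set
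\[
\Pi(\phi):=\chi_0(|z|)\,\pi_\fh\circ\mathrm{Ad}_{g^{-1}},\qquad\cF:=\Pi(\phi)F.
\]
By (H2), $H$ acts trivially on $\fh$. Hence $\Pi$ is a well defined smooth function with compact support in $V$, and $\cF$ is gauge invariant. If $H$ is finite, then $\cF=0$.

For $X\in\fh$ we have $\ip{\Pi(\phi)J}{X}=\chi_0\ip{gXz}{D\phi}$, which is $O(e)$ by (H1). Also $\partial\cF=\Pi'(\phi)[D\phi]F+\Pi(\phi)DF$. So \eqref{YMH} and the Bianchi identity imply
\begin{equation}\label{Max}
|\cF|^2+|\cD\cF|\lesssim e.
\end{equation}
We put $\widetilde\cF=\eta*\cF$ and $\cF_r=\eta_r*\widetilde\cF$.

\subsection{The stress near the vacuum}

\begin{lem}\label{gauge}
There are $p,\ve_0>0$ with the following property. Let $\mathcal B$ be a ball of radius $\rho\geq1$ in $\R^{1+d}$, or in a time slice if $d=3$, and let $\ve^2=\int_{\mathcal B}e$. If $\rho^p\ve\leq\ve_0$, there is a smooth gauge on $\mathcal B$ in which
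\[
\|A\|_{H^1(\mathcal B)}+\|\phi-\phi_0\|_{H^1(\mathcal B)}\lesssim\rho^p\ve.
\]
\end{lem}

\begin{proof}
Rescaling costs only powers of $\rho$, so take $\rho=1$. Uhlenbeck's theorem (\cite{Uh}, see also \cite[Section 2.3]{DK}) states that a smooth connection on the closed unit ball of $\R^3$ or $\R^4$ with $\|F\|_{L^2}$ small has a smooth gauge in which $\|A\|_{H^1}\lesssim\|F\|_{L^2}$. Let $\bar\phi$ be the mean of $\phi$ in this gauge. By (H1), $|\bar\phi|\lesssim1$. Since $H^1\subset L^4$,
\[
\|\partial\phi\|_{L^2}\lesssim\|D\phi\|_{L^2}+\|A\|_{L^4}\|\phi\|_{L^4}\lesssim\ve+\ve\|\partial\phi\|_{L^2}.
\]
Thus $\|\phi-\bar\phi\|_{H^1}\lesssim\ve$, and then $\dist(\bar\phi,G\phi_0)\lesssim\ve$ by (H1). A constant gauge transformation completes the proof.
\end{proof}

Fix a smooth function $0\leq\zeta_0\leq1$ supported in the unit ball of $\R^{1+d}$, with $\int\zeta_0^2=1$.

\begin{lem}\label{local}
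There is $C_0$ such that the following holds. Let $\mathcal B$ be the ball of $\R^{1+d}$ with center $z$ and radius $2\rho$, $\rho\geq1$. Let $\zeta=\zeta_0((\cdot-z)/\rho)$ and $\ve^2=\int_{\mathcal B}e$. Then
\begin{equation}\label{loc}
\int\zeta^2\big(T_\nu-S_\nu[\widetilde\cF]\big)\geq-C\ve^2\big(\rho^{-1}+\rho^{C_0}\ve\big).
\end{equation}
\end{lem}

\begin{proof}
The left side is $O(\ve^2)$, so we may assume that $\rho^{C_0}\ve$ is small and use the gauge of Lemma \ref{gauge}. Let $\varphi=\phi-\phi_0$. We write $O_q$ for a term whose norm in $L^q(\mathcal B)$ is at most $C\rho^C\ve^2$. We call an error \emph{admissible} if it is $O(\ve^2/\rho+\rho^C\ve^3)$. The exponents $C$ do not depend on $C_0$, which is chosen larger than all of them.

Choose an orthonormal basis $X_a$ of $\fh^\perp$ such that $X_a\phi_0=M_af_a$, with $M_a>0$ and $f_a$ orthonormal. The Hessian of $U$ at $\phi_0$ vanishes on $\fg\phi_0$. By (H1) it has an orthonormal eigenbasis $g_b$ on $(\fg\phi_0)^\perp$, with eigenvalues $m_b^2>0$. Put
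\[
F^\fh=\pi_\fh F,\quad F^a=\ip{F}{X_a},\quad W^a=\ip{D\phi}{f_a},\quad Z^b=\ip{D\phi}{g_b},\quad h^b=\ip{\varphi}{g_b}.
\]
The $L^1$ norm of $U(\phi)-\frac12\sum m_b^2(h^b)^2$ is $O(\rho^C\ve^3)$. Hence all these fields are $O(\ve)$ in $L^2(\mathcal B)$, and up to an admissible error in $L^1$,
\begin{align*}
T_\nu=S_\nu[F^\fh]&+\sum_a\Big(S_\nu[F^a]+(W^a\cdot\nu)^2-\frac{\nu\cdot\nu}2\,W^a\cdot W^a\Big)\\
&+\sum_b\Big((Z^b\cdot\nu)^2-\frac{\nu\cdot\nu}2\big(Z^b\cdot Z^b+m_b^2(h^b)^2\big)\Big).
\end{align*}
We now use \eqref{YMH}, the Bianchi identity and $[D_\al,D_\bt]\phi=F_{\al\bt}\phi$. Placing $A,\varphi$ in $L^4$ and $F,D\phi$ in $L^2$, we find $Z^b=dh^b+O_2$ and, modulo $O_{4/3}$,
\begin{equation}\label{lin}
\begin{gathered}
\cD F^\fh=0,\qquad\partial^\al Z^b_\al=m_b^2h^b,\\
dF^a=0,\qquad\partial^\al F^a_{\al\bt}=M_aW^a_\bt,\qquad dW^a=M_aF^a,\qquad\partial^\al W^a_\al=0.
\end{gathered}
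\end{equation}
Recall that $L^{4/3}\subset H^{-1}$ on $\R^{1+d}$.

\emph{Massive scalars.} Multiply the equation for $Z^b$ by $\zeta^2h^b\in L^4$ and integrate by parts. This shows that $\int\zeta^2(Z^b\cdot Z^b+m_b^2(h^b)^2)$ is admissible. The remaining term $(Z^b\cdot\nu)^2$ is nonnegative.

\emph{Massive vectors.} Add a spacelike direction, with index $*$. For each frequency $k$, define a covector $\mathbf k$ and a two-form $f$ on $\R^{1+(d+1)}$ by
\[
\mathbf k=(k,M_a),\qquad f_{\al\bt}=\widehat{\zeta F^a_{\al\bt}}(k),\qquad f_{*\al}=i\,\widehat{\zeta W^a_\al}(k).
\]
By Plancherel's theorem, the contribution of the index $a$ to $\int\zeta^2T_\nu$ is a positive multiple of $\int S_{(\nu,0)}[f]\,dk$. Up to factors of modulus one, the components of $\mathbf k\wedge f$ and $\iota_{\mathbf k}f$ are the Fourier transforms of the errors in the second line of \eqref{lin}, for the pair $(\zeta F^a,\zeta W^a)$. These errors are $O(\ve/\rho+\rho^C\ve^2)$ in $H^{-1}$. Since $|\mathbf k|\sim1+|k|$, Lemma \ref{alg} shows that this contribution is nonnegative up to an admissible error.

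\emph{The photon.} In the same way, \eqref{Pl} with $r=1$ gives $\int S_\nu[\zeta F^\fh]\geq\int S_\nu[\eta*(\zeta F^\fh)]$ up to an admissible error. Commuting $\zeta$ with $\eta$ costs $O(\ve/\rho)$ in $L^2$. Finally $|\cF-F^\fh|\lesssim|\varphi||F|=O_{4/3}$, so that $\zeta\,\eta*F^\fh=\zeta\widetilde\cF+O_2$. This proves \eqref{loc}.
\end{proof}

The factor $\rho^{C_0}$ restricts this lemma to rather small scales. The gauge invariant equations \eqref{Max} allow us to reach much longer waves.

\begin{prop}\label{stress}
Let $1\leq\rho\leq r$, and let $0\leq\zeta\leq1$ be smooth and supported in a bounded time interval. Let $\Omega$ contain the $3r$-neighborhood of $\supp\zeta$, and suppose that every time slice of $\Omega$ carries energy at most $\delta$. Then, with $C_1=C_0+1$,
\begin{equation}\label{str}
\int\zeta^2T_\nu\geq\int\zeta^2S_\nu[\cF_r]-C\Big(\frac1\rho+\rho^{C_1}\sqrt\delta+r\|\partial\zeta\|_{L^\infty}\Big)\int_\Omega e.
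\end{equation}
\end{prop}

\begin{proof}
Integrate \eqref{loc} against $\rho^{-1-d}\zeta^2(z)\,dz$. Each ball that occurs has $\ve^2\leq4\rho\delta$. The resulting weight on the left side differs from $\zeta^2$ by $O(\rho\|\partial\zeta\|_{L^\infty})$, and is supported within $\rho$ of $\supp\zeta$. This gives \eqref{str} with $\widetilde\cF$ in place of $\cF_r$. If $H$ is finite we are done, so let $d=3$.

Apply \eqref{Pl} to $f=\zeta\widetilde\cF$, and let $I=\int_\Omega e$. We have $\|f\|_{L^2}^2\lesssim I$. The part of $\cD f$ in which the derivative falls on $\zeta$ contributes $O(r\|\partial\zeta\|_{L^\infty}I)$. For the other part, bound $|k|$ from below by the spatial frequency and use $L^{6/5}(\R^3)\subset\dot H^{-1}(\R^3)$. By \eqref{Max} and Young's inequality,
\[
\|\zeta\,\eta*\cD\cF\|_{L^2_tL^{6/5}_x}^2\lesssim\|e\mathbf 1_\Omega\|_{L^2_tL^1_x}^2\leq\delta I,
\]
so this part contributes $O(\sqrt\delta\,I)$. To conclude, note that $\eta_r*f-\zeta\cF_r$ is $O(r\|\partial\zeta\|_{L^\infty}\sqrt I)$ in $L^2$.
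\end{proof}

\subsection{Long electromagnetic waves}
It remains to control the first term on the right of \eqref{str}.

\begin{lem}\label{long}
Let $d=3$. For large $n$ put $L=2^n$ and $r=L^{3/4}$. Then
\begin{equation}\label{small}
\lim_{n\to\infty}\ \sup_{L/2\leq t\leq9L}\|\cF_r(t)\|_{L^2}=0.
\end{equation}
Moreover, there are functions $w_n\geq0$ such that $S_\nu[\cF_r]\geq-w_n$ for all $|\nu|\leq4$, and
\begin{equation}\label{sum}
\sum_n\frac1L\int_{L/2}^{9L}\!\!\int\min\Big(1,\frac L{|x|}\Big)w_n\,dxdt<\infty.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{Max}, $\cF$ solves Maxwell's equations with electric and magnetic charges and currents bounded in $L^1(\R^3)$. Let $da$ be the source-free Maxwell field whose data are the divergence-free parts of the data of $\cF$. We take $a_0=0$ and $\dv a=0$, so that $\Box a=0$ with data in $\dot H^1\times L^2$.

By the Gauss laws and Duhamel's formula, the spatial Fourier transform of $(\cF-da)(t)$ is $O(|k|^{-1}+|t|)$. Hence $u=\eta_r*\eta*a$ satisfies
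\begin{equation}\label{ind}
\|(\cF_r-du)(t)\|_{L^2}\lesssim r^{-1/2}+Lr^{-3/2}\lesssim L^{-1/8},\qquad L/2\leq t\leq9L.
\end{equation}
The energy of $u$ tends to zero by dominated convergence, and \eqref{small} follows.

Let $\omega=x/|x|$, $\ell=(1,-\omega)$ and $\bar\partial=\nabla+\omega\partial_t$. Then $du=\ell\wedge\partial_tu+O(|\bar\partial u|)$. Since $\dv u=0$, also $\ell\cdot\partial_tu=O(|\bar\partial u|)$. So \eqref{null} gives $S_\nu[du]\geq-C|\partial u||\bar\partial u|$, and we can take
\[
w_n=C|\partial u||\bar\partial u|+C|\cF_r-du|\big(|\cF_r|+|du|\big).
\]
By \eqref{ind}, the second term makes a finite contribution to \eqref{sum}.

For the first term, cut the data of $a$ with a dyadic partition of unity in $x$. This gives $a=\sum_{j\geq0}a^j$, where $a^j$ is a free wave with data in $1+|x|\sim2^j$ and energy $c_j^2$. By Hardy's inequality, $\sum c_j^2<\infty$ and the partial sums have bounded energy. Given $n$, choose $j_0$ with $2^{j_0}\sim r$, and merge the terms $j\leq j_0$ into one term of index $j_0$. After mollification, $u=\sum_{j\geq j_0}u^j$, where $u^j$ has energy at most $\tilde c_j^{\,2}$, with $\tilde c_{j_0}=O(1)$ and $\tilde c_j=c_j$ for $j>j_0$.

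For $L/2\leq t\leq9L$, Huygens' principle shows that $u^j$ is supported in $\big||x|-t\big|\lesssim2^j$. If $j\geq n+C$, it is supported in $|x|\sim2^j$. We claim that, for $i\leq j$,
\[
\frac1L\int_{L/2}^{9L}\!\!\int\min\Big(1,\frac L{|x|}\Big)\big(|\partial u^i||\bar\partial u^j|+|\partial u^j||\bar\partial u^i|\big)\lesssim2^{-\frac{|i-n|+|j-n|}4}\,\tilde c_i\tilde c_j.
\]
Suppose first that $j\leq n+C$. The integrand is supported in $\big||x|-t\big|\lesssim2^i$. For a free wave, the integral of $|\bar\partial\,\cdot|^2$ over any cone $|x|-t=\mathrm{const}$ is bounded by a multiple of its energy. The Cauchy-Schwarz inequality then gives the bound $C2^{(i-n)/2}\tilde c_i\tilde c_j$, which is enough. If $j>n+C$, the supports are disjoint unless $j-i=O(1)$, and the weight is $O(2^{n-j})$. This proves the claim.

Therefore $|\partial u||\bar\partial u|$ contributes at most $CL^{-1/8}+C\big(\sum_j2^{-|j-n|/4}c_j\big)^2$ to the $n$-th term of \eqref{sum}. This is summable by Young's inequality.
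\end{proof}

When $d=2$ we have $\cF=0$, and we put $w_n=0$.

\section{Proof of Theorem \ref{TH1}}\label{3}

\subsection{Integration of the dynamics}
Let $\mu_t=t^de(t,tv)\,dv$. By finite speed of propagation, $\mu_t(|v|>1+s)\to0$ for all $s>0$. So $\mu_t$ has limit points, and they are measures of mass $\cE$ on the closed unit ball. We show that there is only one.

Fix a positive integer $\Lambda\geq\cE$; in this subsection constants may depend on $\Lambda$. For a unit vector $\theta$ and $|\xi_0|\leq2$, define
\begin{equation}\label{I}
\cI(t):=\max_{\xi\in\R}\Big(\Psi(t,t\xi)-\frac\Lambda2\,t(\xi-\xi_0)^2\Big).
\end{equation}
Since $0\leq\partial_y\Psi\leq\cE$, every maximizer satisfies $|\xi-\xi_0|\leq1$, and
\begin{equation}\label{close}
0\leq\frac{\cI(t)-\Psi(t,t\xi_0)}t\leq\frac{\cE^2}{2\Lambda}.
\end{equation}

\begin{lem}\label{conv}
For almost every $(\theta,\xi_0)$, the limit of $\cI(t)/t$ as $t\to+\infty$ exists.
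\end{lem}

\begin{proof}
Let $L=2^n$ be large, $r=L^{3/4}$, $R=L^{7/8}$ and $t\in[L,8L]$. Fix a smooth even function $0\leq\chi\leq1$ supported in the unit disk of $\R^2$, with $\int\chi^2=1$. Put $\kappa=R^{-2}\chi^2(\cdot/R)$ and $\Psi_n=\kappa*\Psi$. Define $\cI_n$ by \eqref{I} with $\Psi_n$ in place of $\Psi$, so that $|\cI_n-\cI|\lesssim R$. Let $\xi_*=\xi_*(t,\xi_0)$ be the largest maximizer for $\cI_n$, and $y_*=t\xi_*$.

\medskip

\emph{Step 1. There is little energy near the contact point.} Maximality gives, for every $s>0$,
\[
\int(s-|y-y_*|)_+\partial_y^2\Psi_n(t,y)\,dy=\sum_\pm\big(\Psi_n(t,y_*\pm s)-\Psi_n(t,y_*)\big)\leq\frac{\Lambda s^2}t.
\]
Take $s=20R$. It follows that at some time within $R$ of $t$, the slab $|x\cdot\theta-y_*|\leq9R$ carries energy at most $\delta:=40\Lambda R/L$. By finite speed of propagation, every time slice of
\[
\Omega=\{(t',x):|t'-t|\leq2R,\ |x\cdot\theta-y_*|\leq2R\}
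\]
carries energy at most $\delta$. In particular $R^{-2}\int_\Omega e\lesssim1/L$.

\medskip

\emph{Step 2. Almost convexity.} Apply Proposition \ref{stress} with
\[
\zeta(t',x)=\chi\Big(\frac{t'-t}R,\frac{x\cdot\theta-y_*}R\Big),\quad\nu=(-\xi_*,\theta),\quad\rho=L^\gamma,\quad\gamma=\frac1{16(C_1+1)}.
\]
The expression in parentheses in \eqref{str} is $O(L^{-\gamma})$. Let $\bar w_n$ be the convolution of $\kappa$ with $(t,y)\mapsto\int_{x\cdot\theta=y}w_n$. By \eqref{dI} and Lemma \ref{long},
\[
(\partial_t+\xi_*\partial_y)^2\Psi_n(t,y_*)\geq-CL^{-1-\gamma}-\bar w_n(t,y_*).
\]
The left side is the second time derivative, at fixed $\xi=\xi_*$, of the function being maximized. That function touches $\cI_n$ from below at time $t$.

Now $\cI_n$ is a maximum of functions with uniformly bounded second derivatives, so it is semiconvex. Thus it is twice differentiable almost everywhere, and the singular part of $\cI_n''$ is nonnegative. We conclude that $\cI_n'(t_2)\geq\cI_n'(t_1)-b_n$ for almost all $t_1<t_2$ in $[L,8L]$, where
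\[
b_n=b_n(\theta,\xi_0):=CL^{-\gamma}+\int_L^{8L}\bar w_n\big(t,t\xi_*(t,\xi_0)\big)\,dt.
\]

\medskip

\emph{Step 3. The errors are summable.} Comparing the maximality conditions for two values of $\xi_0$ shows that $\xi_*$ is nondecreasing in $\xi_0$. Also $\xi_*=\xi_0+\Lambda^{-1}\partial_y\Psi_n(t,t\xi_*)$, and $\partial_y\Psi_n$ is nondecreasing in $y$. Hence $\xi_0\mapsto\xi_*$ does not decrease distances, and
\[
\int_{-2}^2\bar w_n(t,t\xi_*)\,d\xi_0\leq\int_{-3}^3\bar w_n(t,t\xi)\,d\xi.
\]
Consequently,
\[
\int_{-2}^2b_n\,d\xi_0\lesssim L^{-\gamma}+\frac1L\int_{L/2}^{9L}\!\!\int_{|x\cdot\theta|\leq25L}w_n\,dxdt.
\]
The set of unit vectors $\theta$ with $|x\cdot\theta|\leq25L$ has measure $O(\min(1,L/|x|))$. By \eqref{sum}, $\sum_nb_n<\infty$ for almost every $(\theta,\xi_0)$.

\medskip

\emph{Step 4. Conclusion.} Fix such a pair, and let $s_n=(\cI(2L)-\cI(L))/L$. This sequence is bounded, and Step 2 gives $s_{n+1}\geq s_n-b_n-CR/L$. So $s_n$ has a limit $s_\infty$. By Step 2 again, on $[2L,4L]$ the derivative $\cI_n'$ lies between $s_n-o(1)$ and $s_{n+2}+o(1)$. Therefore $\cI(t)-\cI(2L)=s_\infty(t-2L)+o(L)$ on that interval. Summing over dyadic intervals, we get $\cI(t)/t\to s_\infty$.
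\end{proof}

Let $\Lambda\to\infty$ and use \eqref{close}. For almost every $\theta$, the uniformly Lipschitz functions $\xi\mapsto\Psi(t,t\xi)/t$ converge almost everywhere on $[-2,2]$, hence uniformly. Their second derivatives are the images of $\mu_t$ under $v\mapsto v\cdot\theta$. So the Fourier transforms of any two limit points of $\mu_t$ agree on almost every line through the origin, and by continuity everywhere. This proves that $\mu_t\rightharpoonup\mu$.

\subsection{End of the proof}\label{32}
Let $T_L(t,x)=L^dT(Lt,Lx)$, where $L$ is now any large number. Let $\bar T$ be a weak limit of $T_L$ on $\{t>0\}$ along a sequence $L\to\infty$. It is symmetric, divergence free and supported in $|x|\leq t$. By the previous subsection, $\bar e:=\bar T^{00}$ is the image of $dt\otimes\mu$ under $(t,v)\mapsto(t,tv)$. Thus $\bar T=\mathsf M\bar e$, with $\mathsf M$ bounded and $\mathsf M^{00}=1$. Put $\nu^i=dx^i-(x^i/t)\,dt$. To obtain \eqref{dust} it is enough to prove
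\begin{equation}\label{ker}
\mathsf M\nu^i=0\quad\bar e\text{-almost everywhere},\qquad i=1,\dots,d.
\end{equation}

Consider first a ray $x=vt$. Test $\partial_\al\bar T^{\al\bt}=0$ against
\begin{equation}\label{test}
g(t)\,(x^i-v^it)\,\chi_0\big(|x-vt|/s\big),\qquad g\in C_c^\infty(0,\infty).
\end{equation}
As $s\to0$, the gradient of this function stays bounded. It converges to $g\nu^i$ on the ray and to zero elsewhere. This proves \eqref{ker} on the countably many rays that correspond to atoms of $\mu$.

Next take a point on none of these rays, and an open ball $\mathcal B$ of small radius $s$ around it. For large $L$, every time slice of $L\mathcal B$ carries energy at most $\delta(s)$, where $\delta(s)\to0$ as $s\to0$. Apply Proposition \ref{stress} to $\zeta(\cdot/L)$, with $\zeta\in C_c^\infty(\mathcal B)$, $\rho$ fixed and $r\sim L^{3/4}$ as in Lemma \ref{long}. Here $\Omega$ can be taken to be the dilate of a fixed compact subset of $\mathcal B$. The term with $\cF_r$ disappears in the limit, by \eqref{small}. Letting $L\to\infty$ and then $\zeta\uparrow\mathbf 1_{\mathcal B}$, we obtain
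\[
\int_{\mathcal B}\mathsf M(\nu,\nu)\,d\bar e\geq-C\big(\rho^{-1}+\rho^{C_1}\sqrt{\delta(s)}\big)\,\bar e(\mathcal B).
\]
Let $s\to0$ and then $\rho\to\infty$. By differentiation of measures, $\mathsf M$ is positive semidefinite almost everywhere off the atomic rays.

The function $\Phi=|x|^2/(2t)$ has Hessian $t^{-1}\sum_i\nu^i\otimes\nu^i$. Using the conservation laws twice,
\[
\int\frac{g(t)}t\sum_i\mathsf M(\nu^i,\nu^i)\,d\bar e=\int g''\Phi\,d\bar e=\int tg''(t)\,dt\int\frac{|v|^2}2\,d\mu=0.
\]
Together with positivity, this gives \eqref{ker}, and hence \eqref{dust}.

Finally, for $f\in C_c^\infty(\R^d)$ the functions $t\mapsto\int fT_L^{0i}\,dx$ are uniformly Lipschitz, by conservation of momentum. So their weak convergence in \eqref{dust} implies convergence at $t=1$. Since $|P|\leq e$, this is the second assertion in \eqref{AS}. \qed

\section{Proof of Theorem \ref{TH2}}\label{4}

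\subsection{The case $\lambda>0$}
We need a local form of the integrality of the charge; compare \cite{Gro} for the global statement. Boxes have sides parallel to the axes.

\begin{lem}\label{quant}
Let $Q\subset\R^d$ be a box with sides of length at least one. At a given time, let $\ve^2$ be the energy within distance $10$ of $\partial Q$. Then $\dist\big(\int_Q\varrho,\Z\big)\lesssim\ve^2$.
\end{lem}

\begin{proof}
We may assume that $\ve$ is small. Let $Q_s$ be the box obtained by moving each face outwards by $s\in[0,1]$. Since $|\varrho|\lesssim e$, it is enough to prove the bound for one of the $Q_s$.

In the vortex model, choose $s$ with $\int_{\partial Q_s}e\lesssim\ve^2$. The one-dimensional Sobolev inequality for $|\phi|-1$ gives $|\phi|\geq\frac12$ on $\partial Q_s$. By \eqref{charge} and Stokes' theorem,
\[
2\pi\int_{Q_s}\varrho=\oint_{\partial Q_s}d\arg\phi+\oint_{\partial Q_s}(1-|\phi|^{-2})\,j\in2\pi\Z+O(\ve^2).
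\]

In the monopole model $|\phi|$ may be small on $\partial Q_s$, so we first regularize $\phi$. Cover the closure of $Q_1\setminus Q$ by unit balls with bounded overlap, and take a subordinate partition of unity $\chi_l$ with bounded gradients. Apply Lemma \ref{gauge} on the concentric balls of radius $3$, whose energies we denote by $\ve_l^2$. Let $\sigma_l$ be the unit section that equals $\phi_0$ in the $l$-th gauge. Then
\[
\|\sigma_l-\phi\|_{L^2}+\|D\sigma_l\|_{L^6}\lesssim\ve_l.
\]
If two of the unit balls meet, then on each of them $|\sigma_l-\sigma_{l'}|$ is small in $L^2$ and has a small gradient in $L^6$. Hence it is uniformly small. So $\sum\chi_l\sigma_l$ has length at least $\frac12$, and its normalization $\sigma$ satisfies
\[
\int_{Q_1\setminus Q}|\sigma-\phi|^2+|D\sigma|^2+|F|^2\lesssim\ve^2.
\]
Choose $s$ such that the same bound holds for the integral over $\partial Q_s$. We use 't Hooft's identity \cite{tH,MS}
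\[
\ip{\sigma}{F_{ij}}-\ip{\sigma}{D_i\sigma\times D_j\sigma}=(d\ip{\sigma}{A})_{ij}-\ip{\sigma}{\partial_i\sigma\times\partial_j\sigma}.
\]
The right side has integral in $4\pi\Z$ over $\partial Q_s$. The integral of the left side differs by $O(\ve^2)$ from $\int_{\partial Q_s}\ip{\phi}{F}=4\pi\int_{Q_s}\varrho$.
\end{proof}

Let $Q$ be a box with $\mu(\partial Q)=0$. By Theorem \ref{TH1}, the energy within distance $10$ of $\partial(tQ)$ tends to zero. So the continuous function $t\mapsto\int_{tQ}\varrho(t)$ approaches $\Z$, and it must converge to an integer. These boxes determine the limit points of $t^d\varrho(t,tv)\,dv$. Hence there is a single limit $\bar\varrho$, and $M_*|\bar\varrho|\leq\mu$.

If $\mu(\{v\})<M_*$, then every such box in a small neighborhood of $v$ has $|\bar\varrho(Q)|<1$, and therefore $\bar\varrho(Q)=0$. Thus $\bar\varrho$ is supported in the finite set where $\mu(\{v\})\geq M_*$. It follows that $\bar\varrho=\sum q_l\delta_{v_l}$, with nonzero integers $q_l$.

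It remains to prove the lower bound in \eqref{AS2}. By \eqref{charge}, $\varrho$ is the time component of a divergence-free current $K^\al$. The Bogomolny inequality, written in an arbitrary Lorentz frame, states that
\[
T^{\al\bt}u_\al u_\bt\geq M_*|K^\al u_\al|\qquad\text{whenever }u\cdot u=-1.
\]
In particular $|K|\lesssim e$. Rescale $K$ as in Subsection \ref{32} and pass to a limit $\bar K$. The test functions \eqref{test} show that $\bar K^i=v_l^i\bar K^0$ on the ray $x=v_lt$. Restricting the limiting inequality to this ray and using \eqref{dust}, we get
\[
\mu(\{v_l\})\,|v_l^\al u_\al|\geq M_*|q_l|.
\]
The infimum of $|v_l^\al u_\al|$ over $u\cdot u=-1$ is $\sqrt{1-|v_l|^2}$. This proves that $|v_l|<1$, as well as \eqref{AS2}.

\subsection{The Prasad-Sommerfield limit}
Now let $\lambda=0$ in the monopole model. Since $\partial|\phi|\in L^\infty_tL^2_x$, the boundary condition persists, and $\||\phi(t)|-1\|_{L^6}\lesssim1$ for all $t$. The radial component of $\phi$ is massless, and we treat it as an additional component of the photon. Three changes are needed.

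\medskip

\emph{The local vacuum.} The mean of $\big||\phi|-1\big|$ over a ball of radius $\rho$ is $O(\rho^{-1/2})$. This replaces (H1) in the proof of Lemma \ref{gauge}. That lemma then holds for $\rho\geq\rho_*$, where $\rho_*$ depends on $\cE$, with $\phi_0:=\bar\phi$ and $\frac12\leq|\phi_0|\leq2$. The masses $M_a=|\phi_0|$ are bounded above and below. Only large values of $\rho$ were used in Section \ref{3}.

\medskip

\emph{The long range field.} Let $\Gamma$ be a smooth radial function on $V$, equal to $|\phi|-1$ for $|\phi|\geq\frac12$ and at most $-\frac12$ elsewhere. Put $\mathbf n=\nabla\Gamma(\phi)$. Define a two-form on $\R^{1+4}$, independent of the extra variable, by
\[
\cF_{\al\bt}=\ip{\mathbf n}{F_{\al\bt}},\qquad\cF_{\al*}=\ip{\mathbf n}{D_\al\phi}=\partial_\al\Gamma(\phi).
\]
Since $\ip{\mathbf n}{J}=0$ and $D^\al D_\al\phi=0$, estimate \eqref{Max} still holds. In Lemma \ref{local} there is now no massive scalar. Instead $Z=\ip{D\phi}{\phi_0}/|\phi_0|$ is closed and divergence free modulo $O_{4/3}$, and we adjoin it to $F^\fh$ as its $(\al,*)$ components. Inequality \eqref{Pl} holds for such forms, by Lemma \ref{alg} with the covector $(k,0)$. In Lemma \ref{long} we adjoin to $a$ the free wave $a_*$ that has the initial data of $\Gamma(\phi)$. With these definitions, the proofs in Sections \ref{2} and \ref{3} are unchanged, and give \eqref{AS} and \eqref{dust}.

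\medskip

\emph{The charge.} Let $\varrho'=\frac1{4\pi}\dv\ip{\mathbf n}{B}$, which is $O(e)$. Lemma \ref{quant} holds for $\varrho'$, with $10\rho_*$ in place of $10$. Indeed, in its proof we use balls of radius $\rho_*$, take $\sigma_l=\phi_0/|\phi_0|$ in the $l$-th gauge, and compare $\sigma_l$ with $\mathbf n$ instead of $\phi$. As before, the rescalings of $\varrho'$ converge to some $\sum q_l\delta_{v_l}$.

To compare $\varrho'$ with $\varrho$, note that $|\phi-\mathbf n|\lesssim|\Gamma(\phi)|$. Let $L=2^n\leq t\leq2L$, $r=L^{3/4}$ and $\Gamma_r=\eta_r*\eta*\Gamma(\phi)$. At time $t$ we have $\|\Gamma(\phi)-\Gamma_r\|_{L^2}\lesssim r$, while $\|\Gamma_r\|_{L^6}\lesssim\|\cF_r\|_{L^2}\to0$ by \eqref{small}. Thus, for $f\in C_c^\infty(\R^3)$,
\[
\Big|\int f(x/t)(\varrho-\varrho')\,dx\Big|\lesssim\frac1t\|\Gamma(\phi)\|_{L^2(|x|\leq Ct)}\|B\|_{L^2}\longrightarrow0.
\]
So $\varrho$ has the same limit as $\varrho'$. The proof of the lower bound in \eqref{AS2} is unchanged. This completes the proof of Theorem \ref{TH2}. \qed

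\begin{rem}[Final remarks]
Our results describe the solution at scale $t$. They do not assert that the field along a ray $x=v_lt$ approaches a boosted static solution, as the full soliton resolution conjecture would. Hypothesis (H2) provides the linear equations \eqref{Max}, and we leave open the case of a non-abelian unbroken group of positive dimension.
\end{rem}

\end{document}
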